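\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2.}}

\title[Uniform concavity for ground states]{Uniform concavity and splitting\\ for ground states in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We look for concavity estimates for the ground state $u$ of
$$\begin{cases}
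-\Delta u+V(x)u=\lambda u &\quad\hbox{in $\Omega$},\\
u>0&\quad\hbox{in $\Omega$},\\
u=0&\quad\hbox{on $\partial\Omega$},
\end{cases}$$
which hold uniformly over all bounded convex sets $\Omega\subset\R^N$ and all bounded convex potentials $V$. We prove that $-D^2\log u\geq c(N,\delta)\,\Sigma^{-1}$ on $\{u\geq\delta\max u\}$, where $\Sigma$ is the covariance matrix of $u^2dx$. This bound has the right order in every direction. It follows that $u$ itself is concave on $\{u\geq\delta_N\max u\}$, for some $\delta_N<1$ depending only on $N$. To our knowledge, results of this kind were available only in the plane, even for $V=0$.

The main tool is a splitting theorem: every sequence of ground states, suitably rescaled, subconverges to a product of ground states of convex potentials.

We also show that the matching upper bound, and with it the Harnack inequality for the Hessian of $\log u$, fails for the Dirichlet Laplacian in every dimension $N\geq6$.
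\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Some background}

The shape of a solution of a Dirichlet problem in a convex domain is usually described by showing that some transformation of it is concave. Here we ask how concave it is, and we want an answer that does not deteriorate with the domain. Consider
\begin{equation}\label{eq:main}
\begin{cases}
-\Delta u+V(x)u=\lambda u &\quad\hbox{in $\Omega$},\\
u>0&\quad\hbox{in $\Omega$},\\
u=0&\quad\hbox{on $\partial\Omega$},
\end{cases}
\end{equation}
where $\Omega\subset\R^N$ is open, bounded and convex, and $V:\Omega\to\R$ is bounded and convex. By a \emph{ground state} we mean the solution of a problem of this type, normalized by $\max u=1$ and extended by zero. We always write
$$\phi:=-\log u .$$
The main case is $V=0$. Taking $V$ to be a negative multiple of a positive concave weight $a$, we also cover the equation $-\Delta u=\mu\, a(x)u$, which is the case $p=2$, $q=1$ of the problem studied by Gallo and Squassina \cite{GS}.

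The results closest to ours are collected in the next statement.

\begin{theorem}\label{thm:recap}
Let $V=0$ and let $D$ be the diameter of $\Omega$.
\begin{itemize}
\item $\phi$ is convex \cite{BL76}. This remains true for convex $V$.
\item $D^2\phi$ is positive definite \cite{CF85,KL87}, and in fact $D^2\phi\geq \pi^2D^{-2}I$ \cite{AC11}.
\item If $\theta\in(0,\frac12]$ and $\kappa\geq C_\theta\lambda D^2$, then $(\kappa+\phi)^\theta$ is convex \cite{CF26,QSW26}.
\item If $N=2$, there is an absolute constant $\delta_0<1$ such that $u$ is concave in $\{u\geq\delta_0\}$, with sharp bounds on its second derivatives there \cite{Be18}.
\end{itemize}
\end{theorem}

In the opposite direction, for $N\geq2$ the eigenfunction is never concave in the whole of $\Omega$, and no power $u^\alpha$ with $\alpha>0$ is concave for all convex domains; see \cite[Section 1.1]{GS} and the references there.

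A lower bound for the Hessian is what allows concavity to survive a perturbation, and it is used in this way in \cite[Sections 2 and 7]{GS}. The constant rank theorem gives no quantitative bound, while the bounds of \cite{AC11,CF26,QSW26} involve the diameter and degenerate in thin domains. In such domains $u$ has up to $N$ different length scales, which need not be those of $\Omega$. For instance, in a triangle with inradius $1$ and diameter $D$, the set $\{u\geq\frac12\}$ has width of order $1$ and length of order $D^{1/3}$ \cite{Je95,GJ98}. One expects the eigenvalues of $D^2\phi$ there to be of order $1$ and $D^{-2/3}$, both much larger than $D^{-2}$.

This leads to the following question which, as far as we can trace it, is due to Jerison (see \cite{Je19,Be18}).

\smallskip
\emph{Is $D^2\phi$ comparable on $\{u\geq\frac12\}$ to a constant matrix, with bounds independent of $\Omega$?}
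\smallskip

\noindent The planar theorem of Beck \cite{Be18} quoted above rests on the comparison with an ordinary differential operator developed in \cite{Je95,GJ98}. In higher dimensions there are estimates on the size of the region where $u$ is concentrated \cite{Be21}, but we are not aware of uniform estimates for its Hessian.

\subsection{Main results}

We prove that the lower bound, which is the half of the question concerning concavity, holds in every dimension, and that the upper bound does not.

Let $\Sigma$ be the covariance matrix of the probability measure $u^2dx/\int u^2$. As for any log-concave function, the ellipsoid $\{\xi\cdot\Sigma^{-1}\xi\leq1\}$ and the set $\{u\geq\frac12\}$ are comparable, up to translations and factors depending on $N$.

\begin{theorem}[Uniform strong log-concavity]\label{thm:hess}
For every $N\geq1$ and $\delta\in(0,1)$ there exists $c(N,\delta)>0$ such that every ground state in $\R^N$ satisfies
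$$D^2\phi\geq c(N,\delta)\,\Sigma^{-1}\qquad\hbox{in }\{u\geq\delta\}.$$
\end{theorem}

\begin{remark}
The matrix $\Sigma^{-1}$ cannot be improved. If $D^2\phi\geq M\geq0$ on $\{u\geq\frac12\}$ for a constant matrix $M$, then $M[\xi,\xi]\leq2\log2$ whenever this set contains a chord $[x-\xi,x+\xi]$; hence $M\leq C_N\Sigma^{-1}$. The dependence on $\delta$ is also needed: for $V=|x|$ on long intervals, $u$ converges to an Airy function, for which $\phi''\sim\frac12|x|^{-1/2}$ at infinity. Finally, the result has no analogue for the torsion function, whose Hessian at the center of a long rectangle has an exponentially small eigenvalue.
\end{remark}

The obstructions to power concavity are therefore confined to the region where $u$ is small, uniformly in the domain.

\begin{theorem}[Uniform power concavity]\label{thm:power}
There exists $\alpha(N,\delta)>0$, nondecreasing in $\delta$ and with $\alpha(N,\delta)\to+\infty$ as $\delta\to1$, such that for every ground state and every $0<\alpha\leq\alpha(N,\delta)$ the function $u^\alpha$ is strongly concave in $\{u\geq\delta\}$. Moreover, there exist $\delta_N<1$ and $c_N>0$ such that
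$$D^2u\leq-c_N\,\Sigma^{-1}\qquad\hbox{in }\{u\geq\delta_N\}.$$
\end{theorem}

In particular the maximum point is uniformly nondegenerate. Moreover, the logarithm can be replaced by a stronger transformation which works for all domains at once.

\begin{corollary}\label{cor:universal}
For every $N$ there exists $\Phi_N\in C^2((0,1])$, with $\Phi_N'>0$, $\Phi_N(t)=t$ near $t=1$, and $s\mapsto\Phi_N(e^s)$ strictly convex, such that $\Phi_N(u)$ has negative definite Hessian in all of $\Omega$, for every ground state $u$ in $\R^N$.
\end{corollary}

These results come from a description of all the ways in which ground states can degenerate.

\begin{theorem}[Splitting]\label{thm:split}
Let $(u_n)_n$ be any sequence of ground states in $\R^N$. Up to a subsequence and to rigid motions, there exist a decomposition $z=(z_1,\dots,z_m)\in\R^{d_1}\times\dots\times\R^{d_m}=\R^N$ and lengths $L_{1,n},\dots,L_{m,n}$, with $L_{r+1,n}/L_{r,n}\to+\infty$, such that
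$$u_n(L_{1,n}z_1,\dots,L_{m,n}z_m)\to v_1(z_1)\cdots v_m(z_m)\qquad\hbox{uniformly in }\R^N .$$
Each $v_r$ is continuous, log-concave, vanishes at infinity, and is positive exactly on a nonempty convex open set $\mc O_r$. It belongs to $C^2(\mc O_r)$ and solves
$$-\Delta v_r+V_rv_r=0\quad\hbox{in }\mc O_r,\qquad\hbox{with $V_r$ convex}.$$
The gradients converge locally uniformly in $\mc O_1\times\dots\times\mc O_m$, and the covariance matrices of the rescaled functions converge to a positive definite matrix.
\end{theorem}

Product asymptotics are known for particular families of thin domains, see e.g.\ \cite{FS09,BF10}. In Theorem \ref{thm:split} nothing is assumed on the boundaries, on the cross sections or on the number of scales.

Although the limits are of class $C^2$, the Hessians need not stay bounded along the sequence.

\begin{theorem}[Failure of the upper bound]\label{thm:fail}
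Let $N\geq6$, $\delta\in(0,1)$ and $M>0$. There exist a bounded convex domain $\Omega\subset\R^N$, a unit vector $e$ and points $x,x'\in\{u\geq\delta\}$, where $u$ is the ground state with $V=0$, such that
$$D^2\phi(x)[e,e]\geq M\,e\cdot\Sigma^{-1}e\qquad\hbox{and}\qquad D^2\phi(x)[e,e]\geq M\,D^2\phi(x')[e,e].$$
\end{theorem}

Thus the two-sided question has a negative answer for $N\geq6$. We do not decide whether the upper bound holds for $3\leq N\leq5$. Also, our constants come from a compactness argument and are not explicit.

\medskip

Let us describe the difficulties. After rescaling, the equation only records the shortest scale, and the longer ones are hidden in lower order terms. We recover them from the heat semigroup, whose kernel is log-concave at every time \cite{BL76}. At times lying between two consecutive scales, the semigroup converges to a conditional expectation, and the equality case of Pr\'ekopa's theorem forces the limit to be a product. At times comparable to one scale, log-concavity under translations gives both the convexity of the limit potential and the Dirichlet condition. Both limits are taken in the spirit of Mosco convergence \cite{Mo94}.

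The convergence so obtained is only $C^1$, and by Theorem \ref{thm:fail} it cannot be $C^2$. To reach the Hessian we use Lemma \ref{lem:drift}: if $\phi$ is almost flat at one point in one direction, then the semigroup keeps a first order memory of that direction for a long time. The proof of this lemma follows the familiar way of extracting variance inequalities from Pr\'ekopa's theorem, see e.g.\ \cite{BoL00}.

\medskip

\noindent\textbf{Outline of the paper:} Section \ref{sec:prel} contains the tools on log-concave functions and on the heat flow. Theorem \ref{thm:split} is proved in Section \ref{sec:split}, and it is applied to concavity in Section \ref{sec:appl}. The counterexample is built in Section \ref{sec:further}.

\medskip

\noindent\textbf{Notations:} $\norm{\cdot}$ and $\langle\cdot,\cdot\rangle$ are the norm and the scalar product of $L^2$. Log-concave functions are nonnegative and may vanish. For $U\subset\R^N$, $L^2(U)$ is identified with the functions of $L^2(\R^N)$ vanishing outside $U$. We write $\chi_\sigma:=\chi(\cdot-\sigma)$ for translations. Inequalities between matrices are meant as quadratic forms.

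\section{Preliminary properties of log-concave functions and of the heat flow}\label{sec:prel}

We shall use the following known facts.

\begin{proposition}\label{prop:lc}
\leavevmode
\begin{itemize}
\item[(i)] \cite{Pr73} Marginals of log-concave functions are log-concave.
\item[(ii)] \cite{Du77} Let $S$ be convex and let $f(y,s)$ be log-concave on $\R^k\times S$, with $\int f(y,s)\,dy=1$ for every $s\in S$. Then the functions $f(\cdot,s)$ are, almost everywhere, translates of one another, and their barycenter is affine in $s$.
\item[(iii)] \cite{Bo74} A sequence of centered log-concave probability densities, whose covariance matrices converge to a positive definite matrix, has a subsequence converging weakly to a probability density.
\item[(iv)] \cite[Proposition 2]{CS10} If log-concave probability densities $f_n$ converge weakly to a density $f$, then $f$ is log-concave, $f_n\to f$ a.e., and $e^{a|z|}(f_n-f)\to0$ in $L^1$ for all small $a>0$. If $f$ is continuous, the convergence is also uniform.
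\item[(v)] \cite[Theorems 10.8 and 25.7]{Ro70} If convex functions converge a.e.\ in a convex open set to a finite convex function, they converge locally uniformly. If all these functions are differentiable, the gradients converge locally uniformly too.
\end{itemize}
\end{proposition}

Multiplying by a Gaussian and normalizing, we see from (iv) that log-concave functions which converge weakly in $L^2$ to a nonzero limit converge a.e.

Let $u$ be a ground state. Since $V$ is locally Lipschitz, $u\in C^2(\Omega)\cap C(\R^N)$. For $a\in L^2(\R^N)$, let $T_ta$ be the function $e^{-t(-\Delta+V-\lambda)}(a_{|\Omega})$, with Dirichlet conditions, extended by zero. Thus $T_t$ is a self-adjoint contraction, it preserves positivity, and $T_tu=u$. We set
$$P_tg:=\frac{T_t(ug)}{u}\quad\hbox{in }\Omega,\qquad D_t(a):=\norm{a}^2-\langle a,T_ta\rangle .$$
The quadratic form of the generator is
$$\mc E(a)=\int_\Omega|\nabla a|^2+(V-\lambda)a^2=\int_\Omega u^2\Big|\nabla\frac au\Big|^2,\qquad a\in H^1_0(\Omega),$$
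and $ug\in H^1_0(\Omega)$ if $g$ is Lipschitz. By the spectral theorem and the inequalities $1-e^{-x}\leq x$, $(1-e^{-x/2})^2\leq1-e^{-x}$ and $xe^{-x}\leq1-e^{-x}$, we have
\begin{equation}\label{eq:spec}
D_t(a)\leq t\,\mc E(a),\qquad \norm{a-T_{t/2}a}^2\leq D_t(a),\qquad t\,\mc E(T_{t/2}a)\leq D_t(a)\leq\norm a^2 .
\end{equation}
The first inequality holds for $a\in H_0^1(\Omega)$, the others for every $a\in L^2(\R^N)$.

Let $\Gamma_t(x)=(4\pi t)^{-N/2}e^{-|x|^2/4t}$.

\begin{proposition}[\cite{BL76}]\label{prop:kernel}
The kernel of $T_t$ has the form $\Gamma_t(y-x)S_t(x,y)$, with $S_t$ log-concave on $\R^N\times\R^N$. In particular, if $a\in L^2$ is log-concave, so is $T_ta$. If $a(x,\sigma)$ is jointly log-concave, then $\sigma\mapsto\langle a(\cdot,\sigma),T_ta(\cdot,\sigma)\rangle$ is log-concave.
\end{proposition}

\begin{proof}
By the Feynman--Kac formula, $S_t(x,y)$ is the expectation of
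$$\mathbf 1_{\{\gamma([0,t])\subset\Omega\}}\exp\Big(\lambda t-\int_0^tV(\gamma_s)\,ds\Big),\qquad \gamma_s=x+\tfrac st(y-x)+b_s,$$
where $b$ is a Brownian bridge from $0$ to $0$. This expression is jointly log-concave in $(x,y,b)$, and the law of $b$ is Gaussian, hence log-concave \cite{Bo74}. So $S_t$ is log-concave. The other claims follow from Proposition \ref{prop:lc}(i).
\end{proof}

\begin{lemma}\label{lem:drift}
Let $x\in\Omega$, $t>0$ and $\xi,\omega\in\R^N$, and set $l_\omega(y):=\omega\cdot y$. Then
$$\big|\,\omega\cdot\xi-\nabla(P_tl_\omega)(x)\cdot\xi\,\big|^2\leq2t\,|\omega|^2\,D^2\phi(x)[\xi,\xi].$$
\end{lemma}

\begin{proof}
Since $\Gamma_t(y-x)e^{\omega\cdot(y-x)-t|\omega|^2}=\Gamma_t(y-x-2t\omega)$, the function
$$\Xi(x,\omega):=\phi(x)-\log P_t(e^{l_\omega})(x)+\omega\cdot x+t|\omega|^2$$
equals $-\log\int\Gamma_t(y-x-2t\omega)S_t(x,y)u(y)\,dy$. Hence it is jointly convex in $(x,\omega)$. It is of class $C^2$ by interior parabolic regularity. Since $P_t1=1$, its second derivatives at $(x,0)$, in the directions $(\xi,0)$ and $(0,\omega)$, form the matrix
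$$\begin{pmatrix}D^2\phi[\xi,\xi]&\omega\cdot\xi-\nabla(P_tl_\omega)\cdot\xi\\[2pt] \omega\cdot\xi-\nabla(P_tl_\omega)\cdot\xi&\ 2t|\omega|^2-\big(P_tl_\omega^2-(P_tl_\omega)^2\big)\end{pmatrix}.$$
This matrix is positive semidefinite, and its last entry is at most $2t|\omega|^2$.
\end{proof}

\section{The splitting argument}\label{sec:split}

In this section we prove Theorem \ref{thm:split}. We pass to subsequences without relabeling, and we omit the index $n$ from the lengths.

\step{1}{The scales} After a rigid motion, the measure $u_n^2dx$ has barycenter $0$ and $\Sigma_n={\rm diag}(\ell_1^2,\dots,\ell_N^2)$, with $\ell_1\leq\dots\leq\ell_N$. We may assume that each ratio $\ell_{i+1}/\ell_i$ converges in $[1,+\infty]$. We cut $\{1,\dots,N\}$ into $m$ blocks at the places where the limit is infinite, and we call $L_r$ the smallest $\ell_i$ in the $r$-th block. Put $L_{m+1}:=+\infty$ and
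$$\Lambda_nz:=(L_1z_1,\dots,L_mz_m),\qquad w_n:=\frac{u_n\circ\Lambda_n}{\norm{u_n\circ\Lambda_n}} .$$
The densities $w_n^2$ are centered and log-concave, and their covariance matrices converge to a positive definite diagonal matrix. By Proposition \ref{prop:lc} they converge to a centered log-concave density $w^2$ with that covariance. Let $\mc O$ be the interior of its support, and set $w=0$ outside $\mc O$. Since $|w_n-w|^2\leq|w_n^2-w^2|$, for some $a>0$ we have
\begin{equation}\label{eq:conv}
e^{a|z|}(w_n-w)\to0\ \hbox{ in }L^2(\R^N),\qquad w_n\to w\ \hbox{ locally uniformly in }\mc O .
\end{equation}

We transport $T_t$, $P_t$, $D_t$ and $\mc E$ to the variable $z$, and call them $T^n_t$, $P_t^n$, $D^n_t$ and $\mc E^n$. The inequalities \eqref{eq:spec} and the last two claims of Proposition \ref{prop:kernel} are unchanged, while
$$\mc E^n(a)=\sum_{r=1}^mL_r^{-2}\int w_n^2\Big|\nabla_r\frac{a}{w_n}\Big|^2,$$
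where $\nabla_r$ is the gradient in $z_r$. If $b_n\wto b$ in $L^2$, then $b_n/w_n\wto b/w$ in $L^2_{loc}(\mc O)$, and therefore
\begin{equation}\label{eq:lsc}
\int_{\mc O}w^2\Big|\nabla_r\frac bw\Big|^2\leq\liminf_n L_r^2\,\mc E^n(b_n)\qquad\hbox{for every }r .
\end{equation}

\step{2}{Times between two scales} Fix $r\in\{1,\dots,m\}$ and write $z=(y,s)$, with $y=(z_1,\dots,z_r)$ and $s=(z_{r+1},\dots,z_m)$. Let $\Pi_r$ be the orthogonal projection onto the closed space $\mc H$ of the $L^2$ functions of the form $w(z)g(s)$; for $r=m$, $g$ is a constant. We claim that
\begin{equation}\label{eq:avg}
\frac{t_n}{L_r^2}\to+\infty,\quad\frac{t_n}{L_{r+1}^2}\to0,\quad a_n\to a\in L^2(\mc O)\qquad\Longrightarrow\qquad T^n_{t_n}a_n\wto\Pi_ra ,
\end{equation}
where both convergences of functions are in $L^2(\R^N)$.

The operators are contractions, so by density and \eqref{eq:conv} we may assume $a=wf$ and $a_n=w_nf$, with $f$ bounded. Let $b$ be a weak limit point of $b_n:=T^n_{t_n}a_n$. From $|b_n|\leq\norm f_\infty w_n$ we get $b\in L^2(\mc O)$. By \eqref{eq:spec} we have $L_r^2\mc E^n(b_n)\leq CL_r^2/t_n\to0$. Hence \eqref{eq:lsc}, applied to the blocks $1,\dots,r$, gives $\nabla_y(b/w)=0$ in $\mc O$. The sections of $\mc O$ are convex, so $b\in\mc H$.

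Now let $g=g(s)$ be bounded and Lipschitz. By \eqref{eq:spec},
$$\norm{w_ng-T^n_{t_n}(w_ng)}^2\leq2t_n\,\mc E^n(w_ng)\leq2t_nL_{r+1}^{-2}\norm{\nabla g}_\infty^2\to0 .$$
By self-adjointness, $\langle b,wg\rangle=\langle a,wg\rangle$. The functions $wg$ are dense in $\mc H$, so $b=\Pi_ra$.

\step{3}{The limit is a product} Let $r<m$, let $k$ be the dimension of the variable $y$, and let $\rho(s):=\int w^2\,dy$. This function is continuous and positive on the projection $S$ of $\mc O$. Let $\chi$ be the indicator function of the cube of side $\eps$ centered at $0$, and choose $t_n$ as in \eqref{eq:avg}.

By Proposition \ref{prop:kernel}, the function $z\mapsto\langle\chi_z,T^n_{t_n}\chi_z\rangle$ is log-concave. On the convex set of the $z$ such that $\chi_z$ is supported in $\mc O$, it converges to
$$\norm{\Pi_r\chi_z}^2=\int_S\frac1{\rho(s')}\Big(\int\chi_z(y',s')\,w(y',s')\,dy'\Big)^2ds' .$$
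We divide by $\eps^{N+k}$ and let $\eps\to0$. It follows that $w(y,s)^2/\rho(s)$ is log-concave in $\mc O$, hence on $\R^k\times S$.

This function is the conditional density of $y$ given $s$, and its integral in $y$ equals $1$. By Proposition \ref{prop:lc}(ii), the conditional densities are translates of one another, and their barycenter is affine in $s$. Under $w^2dz$ the variables $y$ and $s$ are centered and uncorrelated, so this affine function is zero. Therefore $y$ and $s$ are independent.

This holds for every $r<m$. Denoting by $v_r^2$ the marginal density of $z_r$, and by $\mc O_r$ the interior of its support, we obtain
\begin{equation}\label{eq:prod}
w(z)=v_1(z_1)\cdots v_m(z_m),\qquad\mc O=\mc O_1\times\dots\times\mc O_m .
\end{equation}
Each $v_r$ is log-concave, and we set it equal to zero outside $\mc O_r$.

\step{4}{Times comparable to one scale} In Steps 4--6 we fix $r$. We write $x$ for the variable $z_r$, and
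$$d:=d_r,\qquad U:=\mc O_r,\qquad v:=v_r,\qquad\varphi:=-\log v .$$
The function $\varphi$ is convex, hence locally Lipschitz in $U$. Let $\hat w$ be the product of the other factors in \eqref{eq:prod}, and let $J\chi:=\chi(z_r)\,\hat w$. Then $J$ is an isometry from $L^2(\R^d)$ into $L^2(\R^N)$.

From now on $\tau$ ranges in $\{1,\frac12,\frac13,\dots\}$. By a diagonal argument, we may assume that the limit
$$\mc D_\tau(\chi):=\lim_nD^n_{\tau L_r^2}(J\chi)$$
exists for every $\tau$ and every $\chi\in L^2(\R^d)$. It is a quadratic form, and $0\leq\mc D_\tau(\chi)\leq\norm\chi^2$. Set
$$\mc F(\chi):=\int_Uv^2\Big|\nabla\frac\chi v\Big|^2=\int_U|\nabla\chi+\chi\nabla\varphi|^2 .$$
We need three properties.
\begin{itemize}
\item[(a)] If $\chi=vg$, with $g$ bounded and Lipschitz, then $\mc D_\tau(\chi)\leq\tau\mc F(\chi)$.
\item[(b)] For every $\chi\in L^2(\R^d)$ there exists $\chi^\tau\in L^2(\R^d)\cap H^1_{loc}(U)$ such that
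$$\norm{\chi^\tau}\leq\norm\chi,\qquad\norm{\chi-\chi^\tau}^2\leq\mc D_\tau(\chi),\qquad\tau\mc F(\chi^\tau)\leq\mc D_\tau(\chi).$$
\item[(c)] If $\chi$ is log-concave and $\norm\chi=1$, then $\sigma\mapsto1-\mc D_\tau(\chi_\sigma)$ is log-concave on $\R^d$.
\end{itemize}

For (a), note that $w_ng(z_r)\to J\chi$ in $L^2$ and that $L_r^2\mc E^n(w_ng)=\int w_n^2|\nabla g|^2\to\mc F(\chi)$. The claim then follows from \eqref{eq:spec}.

For (b), let $b$ be a weak limit point of $T^n_{\tau L_r^2/2}J\chi$. By \eqref{eq:spec} and \eqref{eq:lsc},
$$\norm b\leq\norm\chi,\qquad\norm{J\chi-b}^2\leq\mc D_\tau(\chi),\qquad\tau\int_{\mc O}w^2\Big|\nabla_r\frac bw\Big|^2\leq\mc D_\tau(\chi).$$
We take $\chi^\tau:=J^*b$, which gives the first two inequalities. In $U$, the function $\chi^\tau/v$ is the average of $b/w$ in the other variables, with respect to the probability density $\hat w^2$. So the third inequality follows from Jensen's inequality.

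Property (c) follows from Proposition \ref{prop:kernel}, because $J\chi_\sigma(z)$ is jointly log-concave in $(z,\sigma)$.

\step{5}{The equation} Let $\chi\in C_c^\infty(U)$. By (a), $\mc D_\tau(\chi)\leq\tau\mc F(\chi)$. By (b), $\chi^\tau\to\chi$ in $L^2$, so that $\mc F(\chi)\leq\liminf\mc F(\chi^\tau)\leq\liminf\mc D_\tau(\chi)/\tau$. Hence
\begin{equation}\label{eq:gen}
\lim_{\tau\to0}\frac{\mc D_\tau(\chi)}\tau=\mc F(\chi)=\int|\nabla\chi|^2+\langle V_r,\chi^2\rangle ,
\end{equation}
where $V_r$ is the distribution $|\nabla\varphi|^2-\Delta\varphi$ in $U$.

Take now for $\chi$ a smooth log-concave function with $\norm\chi=1$ and support $\overline{B_\eps(0)}$, for instance a multiple of the standard mollifier. By (c), $-\tau^{-1}\log(1-\mc D_\tau(\chi_\sigma))$ is convex in $\sigma$. By \eqref{eq:gen}, the function $\sigma\mapsto\langle V_r,\chi_\sigma^2\rangle$ is then convex on $\{\sigma\in U:\ d(\sigma,\partial U)>\eps\}$. Letting $\eps\to0$, we see that the distribution $V_r$ has nonnegative Hessian. Thus it is a convex function.

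It follows that $\Delta\varphi=|\nabla\varphi|^2-V_r$ is locally bounded. Since $\varphi$ is convex, $\varphi\in C^{1,1}_{loc}(U)$. Schauder estimates then give $\varphi\in C^2(U)$, and $-\Delta v+V_rv=0$ in $U$.

\step{6}{The boundary condition} Let $x_0\in\partial U$. We show that $v(x)\to0$ as $x\to x_0$.

Fix a closed ball $\overline{B_{2R}(x_1)}\subset U$ and put $\sigma:=x_1-x_0$. Let $\eta$ be a smooth log-concave function, positive exactly in $B_{2R}(x_0)$, and such that $\chi:=v\eta$ has norm $1$. By the convexity of $U$, the function $\chi_{\theta\sigma}$ has compact support in $U$ for every $\theta\in(0,1]$. We first prove that $\chi\in H^1(\R^d)$. Consider
$$\kappa_\tau:=\min_{f\in H^1(\R^d)}\big(\norm{\chi-f}^2+\tau\norm{\nabla f}^2\big)=\int\frac{\tau|\xi|^2}{1+\tau|\xi|^2}\,|\widehat\chi(\xi)|^2d\xi .$$
This number tends to $0$ as $\tau\to0$, and it does not change if $\chi$ is translated. We claim that, for every $\theta\in(0,1]$,
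\begin{equation}\label{eq:two}
\mc D_\tau(\chi_{\theta\sigma})\leq4\kappa_\tau+C_\theta\tau,\qquad\kappa_\tau\leq3\mc D_\tau(\chi_{\theta\sigma})+C_\theta\tau ,
\end{equation}
with $C_\theta$ independent of $\tau$.

Let $\zeta\in C_c^\infty(U)$, $0\leq\zeta\leq1$, be equal to $1$ on the support of $\chi_{\theta\sigma}$. For smooth $f\in H^1(\R^d)$, the triangle inequality for $\mc D_\tau^{1/2}$ and (a) give
$$\mc D_\tau(\chi_{\theta\sigma})^{1/2}\leq\norm{\chi_{\theta\sigma}-\zeta f}+\big(\tau\mc F(\zeta f)\big)^{1/2}\leq\norm{\chi_{\theta\sigma}-f}+\sqrt\tau\,\norm{\nabla f}+C_\theta\sqrt\tau\,\norm f .$$
By density we may take for $f$ the minimizer associated with $\chi_{\theta\sigma}$, which has norm at most $1$. This proves the first inequality in \eqref{eq:two}. For the second, let $h:=(\chi_{\theta\sigma})^\tau$ be given by (b), and use $f=\zeta h$ as a competitor. Then $\norm{\chi_{\theta\sigma}-f}^2\leq\mc D_\tau(\chi_{\theta\sigma})$, and
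$$\nabla f=\zeta(\nabla h+h\nabla\varphi)+h(\nabla\zeta-\zeta\nabla\varphi)$$
gives $\tau\norm{\nabla f}^2\leq2\mc D_\tau(\chi_{\theta\sigma})+C_\theta\tau$. The claim follows.

By (a) we have $\mc D_\tau(\chi)\leq C\tau$, and by \eqref{eq:two} we have $\mc D_\tau(\chi_\sigma)\to0$. Since $q\leq-\log(1-q)$ for $q<1$, and $-\log(1-q)\leq2q$ for $q\in[0,\frac12]$, property (c) yields, for small $\tau$,
$$\mc D_\tau(\chi_{\theta\sigma})\leq2\mc D_\tau(\chi)+2\theta\,\mc D_\tau(\chi_\sigma).$$
Together with \eqref{eq:two}, this gives $\kappa_\tau\leq24\,\theta\,\kappa_\tau+C'_\theta\tau$. Choosing $\theta=1/48$ we get $\kappa_\tau=O(\tau)$, that is, $\chi\in H^1(\R^d)$.

Hence $v\in H^1(B_R(x_0))$, and $v=0$ outside $U$. Choose coordinates in which $x_0=0$ and $U\subset\{x^1>0\}$. The function $v$ is bounded, and the convex function $V_r$ is bounded from below on bounded sets. So $-\Delta v\leq C$ in $U\cap B_R$. Let
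$$\beta(x):=K\big(|x|^2+(d+1)\,x^1(2R-x^1)\big),$$
with $2K\geq C$ and $KR^2>\sup v$. Then $-\Delta\beta=2K$ and $(v-\beta)_+\in H^1_0(U\cap B_R)$. By the weak maximum principle, $v\leq\beta$ in $U\cap B_R$. Since $\beta(0)=0$, we conclude.

\step{7}{Conclusion} By Step 6 each $v_r$ is continuous on $\R^{d_r}$. Being log-concave and square integrable, it vanishes at infinity. Thus $w$ is continuous, and $w_n\to w$ uniformly by Proposition \ref{prop:lc}(iv). By Step 5, $\log w$ is differentiable in $\mc O$, so Proposition \ref{prop:lc}(v) gives
\begin{equation}\label{eq:C1}
\log w_n\to\log w\qquad\hbox{in }C^1_{loc}(\mc O).
\end{equation}
Since $u_n\circ\Lambda_n=w_n/\max w_n$, Theorem \ref{thm:split} follows after dividing each $v_r$ by its maximum. \qed

\section{Applications to concavity}\label{sec:appl}

We keep the notation of Section \ref{sec:split}. Observe that if $u_n(x_n)\geq\delta>0$, then, up to a subsequence,
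\begin{equation}\label{eq:points}
\Lambda_n^{-1}x_n\to\bar z\in\mc O,\qquad w(\bar z)\geq\delta\max w .
\end{equation}
Indeed, $w_n\to w$ uniformly, and $w$ is continuous and vanishes at infinity and outside $\mc O$.

\begin{proof}[Proof of Theorem \ref{thm:hess}]
Assume that the claim is false. Then there exist ground states $u_n$, points $x_n$ with $u_n(x_n)\geq\delta$, and vectors $\xi_n$ such that
$$\xi_n\cdot\Sigma_n^{-1}\xi_n=1,\qquad\eps_n:=D^2\phi_n(x_n)[\xi_n,\xi_n]\to0 .$$
We apply Theorem \ref{thm:split} and \eqref{eq:points}. The matrices $\Lambda_n^{-1}\Sigma_n\Lambda_n^{-1}$ converge to a positive definite matrix, so we may also assume that $\zeta_n:=\Lambda_n^{-1}\xi_n\to\zeta\neq0$.

Fix a block $r$ and a unit vector $e$ in that block, and let $l(z):=e\cdot z$. We shall prove that $e\cdot\zeta=0$; since $r$ and $e$ are arbitrary, this is a contradiction. Choose
$$t_n:=L_r^2\,\min\Big\{\big(\eps_n+\tfrac1n\big)^{-1/2},\ \frac{L_{r+1}}{L_r}\Big\}.$$
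These times are admissible in \eqref{eq:avg}, and $t_n\eps_n/L_r^2\to0$. Lemma \ref{lem:drift}, with $\xi=\xi_n$ and $\omega=e/L_r$, reads in the variable $z$ as
\begin{equation}\label{eq:memory}
\big|\,e\cdot\zeta_n-\nabla(P^n_{t_n}l)(\Lambda_n^{-1}x_n)\cdot\zeta_n\big|^2\leq\frac{2t_n\eps_n}{L_r^2}\to0 .
\end{equation}

We now show that $\nabla P^n_{t_n}l\to0$ locally uniformly in $\mc O$. Write
$$l=g_+-g_-,\qquad g_\pm:=\log(1+e^{\pm l}).$$
The functions $g_\pm$ are positive and grow at most linearly. They are log-concave, because $t\mapsto\log(1+e^t)$ is the integral over $(-\infty,t)$ of the log-concave function $(1+e^{-s})^{-1}$. By \eqref{eq:conv}, $w_ng_\pm\to wg_\pm$ in $L^2$. As $g_\pm$ depend only on $z_r$, \eqref{eq:avg} and \eqref{eq:prod} give
$$T^n_{t_n}(w_ng_\pm)\wto\Pi_r(wg_\pm)=c_\pm w,\qquad c_\pm:=\int g_\pm w^2>0 .$$
The functions on the left are log-concave, so they converge a.e. By Proposition \ref{prop:lc}(v), their logarithms converge in $C^1_{loc}(\mc O)$. Subtracting \eqref{eq:C1}, we obtain $P^n_{t_n}g_\pm\to c_\pm$ in $C^1_{loc}(\mc O)$. Hence $\nabla P^n_{t_n}l\to0$ locally uniformly, and \eqref{eq:memory} gives $e\cdot\zeta=0$.
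\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
Let $\gamma(N,\delta)$ be the supremum of $\nabla\phi(x)\cdot\Sigma\nabla\phi(x)$ over all ground states in $\R^N$ and all $x\in\{u\geq\delta\}$. Consider any sequence of ground states and of points with $u_n(x_n)\geq\delta$. By \eqref{eq:C1} and \eqref{eq:points}, along a subsequence,
$$\nabla\phi_n(x_n)\cdot\Sigma_n\nabla\phi_n(x_n)\to\nabla\log w(\bar z)\cdot\Sigma_\infty\nabla\log w(\bar z),$$
where $\Sigma_\infty$ is the covariance matrix of $w^2$. Hence $\gamma(N,\delta)<+\infty$. If $u_n(x_n)\to1$, then $\bar z$ is a maximum point of $w$ and the limit is zero. Hence $\gamma(N,\delta)\to0$ as $\delta\to1$.

The function $\gamma$ is nonincreasing in $\delta$, and we may take the constant $c$ of Theorem \ref{thm:hess} nondecreasing in $\delta$. Set $\alpha(N,\delta):=c/(2\gamma)$. In $\{u\geq\delta\}$ we have $\nabla\phi\otimes\nabla\phi\leq\gamma\,\Sigma^{-1}$. So, for $0<\alpha\leq\alpha(N,\delta)$,
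\begin{equation}\label{eq:alpha}
-\frac{D^2(u^\alpha)}{\alpha u^\alpha}=D^2\phi-\alpha\,\nabla\phi\otimes\nabla\phi\geq\frac c2\,\Sigma^{-1}\qquad\hbox{in }\{u\geq\delta\}.
\end{equation}
This proves the first claim. For the second, choose $\delta_N$ with $\alpha(N,\delta_N)\geq1$ and take $\alpha=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:universal}]
By the properties of $\alpha(N,\cdot)$, there is a continuous function $a:(0,1]\to(0,1]$ such that $a(t)\leq\alpha(N,t)$ for $t<1$, and $a=1$ near $t=1$. Define $\Phi=\Phi_N$ by
$$t\,\Phi''(t)=\big(a(t)-1\big)\Phi'(t),\qquad\Phi(1)=\Phi'(1)=1 .$$
Then $\Phi'>0$ and $\Phi(t)=t$ near $1$. The second derivative of $s\mapsto\Phi(e^s)$ is $e^sa(e^s)\Phi'(e^s)>0$. Finally,
$$D^2\big(\Phi(u)\big)=-u\,\Phi'(u)\big(D^2\phi-a(u)\,\nabla\phi\otimes\nabla\phi\big),$$
which is negative definite by \eqref{eq:alpha}.
\end{proof}

\section{Further results: failure of the upper bound}\label{sec:further}

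The counterexample has three scales. We first build a convex potential with a small crease, which hardly changes the ground state but is detected by its Hessian. We then reproduce this potential by means of one more, very thin, direction.

\begin{proof}[Proof of Theorem \ref{thm:fail}]
Let $k:=N-2\geq4$. For small $\eps>0$, put $\ell:=\eps^{-9/4}$ and
$$Q:=\{(y,s)\in\R^k\times\R:\ |y|<1,\ |s|<\ell\},\qquad V(y,s):=\max\Big\{|y|,\ \eps\Big(1+\frac{|s|}\ell\Big)\Big\}.$$
Let $v_\eps$ be the ground state of $-\Delta+V$ in $Q$, let $\lambda_\eps$ be its eigenvalue, and let $\psi:=-\log v_\eps$. By symmetry and log-concavity, $v_\eps(0)=1$. In Steps 1 and 2 the constants do not depend on $\eps$.

\step{1}{The crease does not change the ground state} The ground state of $-\Delta+|y|$ in $Q$ has the form $v_0(y)\cos(\pi s/2\ell)$, with $v_0$ independent of $\eps$. Call $\lambda^0$ its eigenvalue. For small $\eps$, the spectral gap of this operator is $3\pi^2/4\ell^2$. We have $0\leq V-|y|\leq2\eps\,\mathbf 1_{\{|y|\leq2\eps\}}$, so
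$$\frac{\langle v_\eps,(-\Delta+|y|-\lambda^0)v_\eps\rangle}{\norm{v_\eps}^2}\leq\lambda_\eps-\lambda^0\leq C\eps^{k+1}=o(\ell^{-2}).$$
Therefore, after normalization in $L^2$, the functions $v_\eps(y,\ell s)$ converge in $L^2$ to a multiple of $v_0(y)\cos(\pi s/2)$. By Proposition \ref{prop:lc}(iv),
\begin{equation}\label{eq:cos}
v_\eps(y,\ell s)\to v_0(y)\cos(\pi s/2)\qquad\hbox{uniformly as }\eps\to0 .
\end{equation}
In particular $\psi$ is uniformly bounded in a fixed ball around $0$. By convexity and the equation
\begin{equation}\label{eq:psi}
\Delta\psi=|\nabla\psi|^2+\lambda_\eps-V,
\end{equation}
in a smaller fixed ball we have $|\nabla\psi|\leq C$ and $0\leq D^2\psi\leq CI$.

\step{2}{The crease changes the Hessian} The right-hand side of \eqref{eq:psi} is locally Lipschitz, so $h:=\psi_{ss}$ is continuous, nonnegative and in $H^1_{loc}$. Moreover $|\nabla\psi_s|^2\leq Ch$ near $0$, because $0\leq D^2\psi\leq CI$. For $|y|<\eps$ we have $V=\eps(1+|s|/\ell)$. Differentiating \eqref{eq:psi} twice in $s$ we obtain, for $|y|<\eps$ and $|s|<\eps/2$,
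$$-\Delta h+2\nabla\psi\cdot\nabla h+Ch\geq V_{ss}=\frac{2\eps}\ell\,\mu ,$$
where $\mu$ is the surface measure of $\{s=0\}$. Thus $\tilde h(y,s):=\ell\eps^{-2}h(\eps y,\eps s)$ satisfies
$$-\Delta\tilde h+B\cdot\nabla\tilde h+C\eps^2\tilde h\geq2\mu\qquad\hbox{in }Z:=\{|y|<1,\ |s|<\tfrac12\},$$
with $|B|\leq C\eps$. The Lipschitz function
$$\beta(y,s):=\frac{1-|y|^2}{2k}-|s|+s^2$$
is nonpositive on $\partial Z$ and satisfies $-\Delta\beta=2\mu-1$. For small $\eps$ it is therefore a subsolution, and the weak maximum principle gives $\tilde h(0)\geq\beta(0)$. This means that
\begin{equation}\label{eq:big}
\psi_{ss}(0)\geq\frac{\eps^2}{2k\ell}=\frac{\eps^{-1/4}}{2k}\,\ell^{-2}.
\end{equation}

\step{3}{From the potential to a domain} Fix $\eps$. For small $\eta>0$, let $H:=1-\frac12\eta^2V$ and
$$\Omega_\eta:=\Big\{(t,y,s)\in\R\times Q:\ |t|<\frac\pi2\,\eta\,H(y,s)\Big\}\subset\R^N .$$
This set is convex, since $H$ is concave. The Dirichlet eigenvalues of its sections in the variable $t$ are $j^2(\eta H)^{-2}$, $j\geq1$, and
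$$\eta^{-2}+V\leq(\eta H)^{-2}\leq\eta^{-2}+V+O(\eta^2).$$
We test the Rayleigh quotient with $v_\eps$ times the first eigenfunction of the section, normalized in $L^2(dt)$. Since $|\nabla H|=O(\eta^2)$, we get $\lambda_1(\Omega_\eta)\leq\eta^{-2}+\lambda_\eps+O(\eta^2)$.

Conversely, let $f$ be the positive first eigenfunction of $\Omega_\eta$ with $\norm f=1$. Let $\varrho(y,s):=\norm{f(\cdot,y,s)}_{L^2(dt)}$, which belongs to $H^1_0(Q)$. Let $f^\perp$ be the part of $f$ orthogonal, on each section, to the first eigenfunction of the section. Then
$$\lambda_1(\Omega_\eta)-\eta^{-2}\geq\int_Q\big(|\nabla\varrho|^2+V\varrho^2\big)+3\eta^{-2}\norm{f^\perp}^2 .$$
As $\eta\to0$, it follows that $\norm{f^\perp}\to0$ and $\varrho\to v_\eps/\norm{v_\eps}$ in $L^2$. By Proposition \ref{prop:lc}(iv), the ground state $u$ of $\Omega_\eta$ satisfies
\begin{equation}\label{eq:thin}
u(\eta t,y,s)\to v_\eps(y,s)\cos t\qquad\hbox{uniformly as }\eta\to0,
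\end{equation}
where the limit is extended by zero for $|t|\geq\pi/2$.

\step{4}{Conclusion} Let $e$ be the direction of the $s$-axis; by symmetry it is an eigenvector of $\Sigma$. By \eqref{eq:cos} and \eqref{eq:thin}, there is $c_\delta>0$ with the following property. If $\eps$ is small, and then $\eta$ is small, we have $e\cdot\Sigma^{-1}e\leq C\ell^{-2}$, and $u\geq\delta$ on the segment $I:=\{se:\ |s|\leq c_\delta\ell\}$.

Since $0\leq\phi\leq\log(1/\delta)$ on $I$, there is $x'\in I$ such that
$$D^2\phi(x')[e,e]\leq2\log(1/\delta)\,(c_\delta\ell)^{-2}.$$
On the other hand, $\phi(se)\to\psi(0,s)$ near $s=0$ as $\eta\to0$. We apply this to a second difference of $\psi(0,\cdot)$ at $0$, with a small fixed step. By \eqref{eq:big}, for small $\eta$ there is $x\in I$ such that
$$D^2\phi(x)[e,e]\geq\frac{\eps^{-1/4}}{4k}\,\ell^{-2}.$$
Taking $\eps$ small enough we obtain both inequalities of the theorem.
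\end{proof}

\begin{remark}
Steps 1 and 2 show that, if convex potentials are allowed, the upper bound already fails for $N\geq5$. The construction needs $\eps^{k+1}\ell^2$ bounded and $\eps^2\ell$ large, and these two conditions are compatible only for $k\geq4$. This suggests that for $V=0$ the upper bound may hold when $N\leq5$, but we have not proved it.
\end{remark}

\begin{remark}
Our proofs use the linear heat flow throughout. It would be interesting to know whether Theorem \ref{thm:split} has an analogue for the first eigenfunction of the $p$-Laplacian.
\end{remark}

\end{document}
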